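\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[enumerate,1]{label={(\roman*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{alphcor}[alphthm]{Corollary}
\newtheorem{alphlem}[alphthm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\title[Borel and measurewise amenability]{Borel and measurewise amenability for standard Borel groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

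\begin{abstract}
We show that every measurewise amenable standard Borel groupoid with a Borel Haar system is Borel amenable.
In particular, measure-hyperfinite countable Borel equivalence relations are amenable, the Fr\'echet hierarchy of Jackson--Kechris--Louveau collapses to its first level, and amenability passes to increasing unions.
We build on Kranz's idea of averaging measures and Reiter functions along one strictly positive density, and we also average rates of convergence along that density.
This makes diagonal arguments possible, and Choquet's capacitability argument then takes the place of $\sigma$-compactness.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Amenability entered the study of orbits through the work of Zimmer \cite{Zim78}.
In the presence of a measure it is well understood: by the Connes--Feldman--Weiss theorem, an amenable countable measured equivalence relation is hyperfinite once a null set is discarded \cite{CFW81}.
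In descriptive set theory no set may be discarded, and much less is known.
Dougherty--Jackson--Kechris asked whether a countable Borel equivalence relation is hyperfinite if it is \emph{measure-hyperfinite}, that is, hyperfinite almost everywhere for every probability measure \cite{DJK94}.

Jackson--Kechris--Louveau \cite{JKL02} placed several notions between these two properties.
They call a relation \emph{amenable} if it has a sequence of Borel Reiter functions which is asymptotically invariant at every pair of related points.
To accommodate increasing unions, they also allow limits iterated along a countable ordinal $\alpha$, which leads to \emph{$\alpha$-amenable} and \emph{Fr\'echet-amenable} relations.
This gives the implications
\begin{equation}\label{eq-chain}
\text{hyperfinite}\Rightarrow\text{amenable}\Rightarrow\text{Fr\'echet-amenable}\Rightarrow\text{measure-hyperfinite}.
\end{equation}
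Whether they can be reversed is a long-standing problem (see \cite[Section~6]{JKL02} and \cite{Kec24}).
For groupoids with uncountable orbits, the corresponding problem is whether \emph{measurewise} amenability \cite{ADR00} implies \emph{Borel} amenability \cite{Ren15}.

The positive results we are aware of either assume compactness or give up Borel measurability.
Under the continuum hypothesis, Kechris obtained universally measurable invariant means for measure-hyperfinite relations \cite{Kec93}.
Anantharaman-Delaroche--Renault showed that measurewise amenability implies topological, and hence Borel, amenability for locally compact groupoids with countable orbits \cite{ADR00}.
Frisch--Kechris--Shinko--Vidny\'anszky obtained Borel amenability for measurewise amenable continuous actions of countable groups on $\sigma$-compact Polish spaces \cite{FKSV21}.
Most recently, Kranz treated all $\sigma$-compact locally compact groupoids with a Hausdorff unit space and a Haar system \cite{Kra26}.
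We remove all topological hypotheses, working in ZFC.

\begin{alphthm}[Theorem~\ref{thm-main}]\label{thm-intro}
A standard Borel groupoid with a Borel Haar system is Borel amenable if and only if it is measurewise amenable.
\end{alphthm}

This reverses the last two implications in \eqref{eq-chain}.

\begin{alphcor}[Corollary~\ref{cor-cber}]\label{cor-intro}
For countable Borel equivalence relations, amenability, Fr\'echet-amenability and measure-hyperfiniteness are equivalent.
Moreover, an increasing union of a sequence of amenable countable Borel equivalence relations is amenable.
\end{alphcor}

We do not decide whether the first implication in \eqref{eq-chain} can be reversed.
Corollary~\ref{cor-intro} shows that this is the same question as the one of Dougherty--Jackson--Kechris.
Theorem~\ref{thm-intro} also applies to Borel actions of locally compact groups (Corollary~\ref{cor-action}).

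Let us describe the proof; the definitions are given in Section~\ref{sec-def}.
Its starting point is the key idea of \cite{Kra26}.
Fix a strictly positive probability density $p$ for the Haar system.
Averaging an arbitrary measure $\mu$ on the unit space along $p$ makes it quasi-invariant, and averaging the Reiter functions of the new measure along $p$ turns them into Reiter functions for $\mu$.
As in \cite{ADR00,FKSV21}, the Hahn--Banach theorem then provides Reiter functions which are uniformly good on any given compact set, for a suitable Polish topology on the unit space.
If countably many compact sets cover the unit space, this is enough.

In general one has to pass from iterated limits to a single limit.
Suppose that Reiter functions $g_{m,n}$ become invariant as first $n\to\infty$ and then $m\to\infty$.
At a unit $x$ and a time $n$, only the indices $m$ below some threshold $M_n(x)$ can be trusted, and $M_n(x)$ may tend to infinity arbitrarily slowly.
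Thus no diagonal $m=m(n)$ need work for all $x$, while letting $m$ depend on $x$ destroys invariance.
Boykin--Jackson introduced the extra hypothesis of \emph{Borel boundedness} to deal with this difficulty for hyperfiniteness \cite{BJ07}.

For amenability no extra hypothesis is needed, because the thresholds can be averaged too.
Repeatedly averaging $2^{-M_n}$ along $p$ and taking a logarithm gives thresholds $N_n\le M_n$ which still tend to infinity, but whose increments along arrows stay bounded in probability.
The mean of $g_{m,n}$ over $m\le N_n(x)$ is then almost unaffected by these increments.
Call a function on the unit space \emph{attainable} if it asymptotically bounds the defect of one sequence of Reiter functions, simultaneously for all quasi-invariant measures.
The outcome is the following statement.

\begin{alphlem}[Lemma~\ref{lem-diagonal}]\label{lem-intro}
A pointwise limit of a sequence of attainable functions is attainable.
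\end{alphlem}

Lemma~\ref{lem-intro} supplies the continuity along increasing unions that is needed to run the proof of Choquet's capacitability theorem \cite{Cho59}.
That proof takes us from compact sets to the whole unit space and yields one Reiter sequence for all quasi-invariant measures.
A last application of Kranz's averaging, now to Dirac measures, gives convergence at every arrow.

\subsection*{Declaration of AI usage}
The proofs and the text of this paper were produced by an AI model. They have not been refereed.

\section{Amenable Borel groupoids}\label{sec-def}

A \emph{standard Borel groupoid} is a groupoid $G$ with a standard Borel structure for which the unit space $X=G^{(0)}$ is a Borel set and the range map $r$, the source map $s$, multiplication and inversion are Borel.
We write $G^x=r^{-1}(x)$ and $\N=\{1,2,\dots\}$.
All measures are Borel measures.
We refer to \cite{ADR00,Ren15} for background on groupoids and to \cite{Kec95} for descriptive set theory.

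\begin{defi}[Borel Haar system]\label{def-haar}
A \emph{Borel Haar system} on $G$ is a family $\lambda=(\lambda^x)_{x\in X}$ of measures on the fibers $G^x$ with the following properties.
\begin{enumerate}
\item For each Borel $f\colon G\to[0,\infty]$, the function $\lambda(f)\colon x\mapsto\int f\,d\lambda^x$ is Borel.
\item For each $\gamma\in G$, left multiplication by $\gamma$ carries $\lambda^{s(\gamma)}$ to $\lambda^{r(\gamma)}$.
\item There is a Borel function $p\colon G\to(0,\infty)$ with $\lambda(p)=1$.
\end{enumerate}
\end{defi}

Condition (iii) is the usual properness assumption.
It holds whenever the measures $\lambda^x$ are non-zero and $G$ is a countable union of Borel sets which have finite measure in every fiber (compare \cite[Lemma~3.1]{Kra26}).
From now on we fix $G$, $\lambda$ and $p$.

\begin{nota}
A \emph{density} is a Borel function $g\colon G\to[0,\infty)$ with $\lambda(g)=1$.
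Its \emph{defect} at an arrow $\gamma$ and its \emph{mean defect} at a unit $x$ are
\[
D_g(\gamma)\coloneqq\int|g(\eta)-g(\gamma^{-1}\eta)|\,d\lambda^{r(\gamma)}(\eta),
\qquad
d_g(x)\coloneqq\int D_g(\gamma)p(\gamma)\,d\lambda^x(\gamma).
\]
Both are Borel functions with values in $[0,2]$, and both are convex in $g$.

For a bounded Borel function $u$ on $X$, put
\[
Pu(x)\coloneqq\int u(s(\gamma))p(\gamma)\,d\lambda^x(\gamma).
\]
For a probability measure $\mu$ on $X$, we write $\mu\circ\lambda\coloneqq\int\lambda^x\,d\mu(x)$, and we let $\hat\mu\coloneqq p\cdot(\mu\circ\lambda)$.
This is a probability measure on $G$ equivalent to $\mu\circ\lambda$.
Its image under $r$ is $\mu$, and we denote its image under $s$ by $\mu P$.
Thus
\[
\int u\,d(\mu P)=\int Pu\,d\mu,\qquad \int d_g\,d\mu=\int D_g\,d\hat\mu .
\]
\end{nota}

\begin{defi}[Borel amenability]
The groupoid $G$ is \emph{Borel amenable} if there are densities $g_n$ such that $D_{g_n}(\gamma)\to0$ for every $\gamma\in G$.
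\end{defi}

\begin{defi}[Reiter sequences]
Let $\mu$ be a probability measure on $X$.
A sequence of densities $(g_n)_n$ is a \emph{Reiter sequence for $\mu$} if $\int d_{g_n}\,d\mu\to0$.
\end{defi}

Since $0\le D_{g_n}\le2$, this is equivalent to $D_{g_n}\to0$ in $\hat\mu$-measure.
It is therefore also equivalent to
\begin{equation}\label{eq-ac}
\int D_{g_n}\,d\kappa\to0\quad\text{for every probability measure }\kappa\ll\mu\circ\lambda,
\end{equation}
that is, to weak-$*$ convergence $D_{g_n}\to0$ in $L^\infty(G,\mu\circ\lambda)$.

\begin{defi}[Measurewise amenability]
A probability measure $\sigma$ on $X$ is \emph{quasi-invariant} if inversion preserves the null sets of $\sigma\circ\lambda$.
The groupoid $G$ is \emph{measurewise amenable} if every quasi-invariant probability measure has a Reiter sequence.
\end{defi}

These are the notions of \cite[Section~2]{Ren15} and \cite[Proposition~3.2.14]{ADR00}.
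One often asks only that $\lambda(g_n)\le1$ and $\lambda(g_n)\to1$.
This makes no difference, since adding $((1-\lambda(g_n))\circ r)\cdot p$ to $g_n$ produces a density and changes the defect at $\gamma$ by at most $2-\lambda(g_n)(r(\gamma))-\lambda(g_n)(s(\gamma))$.

A countable Borel equivalence relation $E$ on a standard Borel space $X$ is a standard Borel groupoid with $r(x,y)=x$ and $s(x,y)=y$.
By the Lusin--Novikov theorem, the counting measures form a Borel Haar system.
A density is then a Borel assignment of a probability vector $g(x,\cdot)$ on the class of $x$ to each point $x$, and $D_g(x,y)=\|g(x,\cdot)-g(y,\cdot)\|_1$.

\begin{defi}[Amenable equivalence relations, \cite{JKL02}]
Let $\Fr_1$ be the cofinite filter on $I_1=\N$.
For a countable ordinal $\alpha>1$, choose ordinals $\alpha_m\geq1$ which equal $\beta$ if $\alpha=\beta+1$ and increase to $\alpha$ if $\alpha$ is a limit.
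Let $I_\alpha$ be the disjoint union of the sets $I_{\alpha_m}$, and let $\Fr_\alpha$ consist of the subsets whose $m$-th part lies in $\Fr_{\alpha_m}$ for all but finitely many $m$.

A countable Borel equivalence relation $E$ is \emph{$\alpha$-amenable} if there are densities $(g_i)_{i\in I_\alpha}$ with $D_{g_i}\to0$ pointwise along $\Fr_\alpha$.
It is \emph{amenable} if it is $1$-amenable, that is, Borel amenable.
It is \emph{Fr\'echet-amenable} if it is $\alpha$-amenable for some countable $\alpha$.
\end{defi}

Finally, $E$ is \emph{hyperfinite} if it is an increasing union of a sequence of Borel equivalence relations with finite classes.
It is \emph{measure-hyperfinite} if, for each probability measure $\mu$ on $X$, its restriction to some $\mu$-conull Borel set is hyperfinite.

\section{Comparison of the two notions}

We average three things along $p$: measures, Reiter functions, and rates of convergence.
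The first two are handled by the following Borel form of \cite[Lemma~3.2]{Kra26}, whose proof we adapt.
For a density $g$, put
\[
(p*g)(\eta)\coloneqq\int p(\xi)g(\xi^{-1}\eta)\,d\lambda^{r(\eta)}(\xi).
\]
By Tonelli's theorem and left invariance, $\lambda(p*g)=1$.
The set where $p*g$ is infinite is thus null in every fiber.
We redefine $p*g$ to be zero there and obtain a density.

\begin{lemma}[Averaging measures and Reiter functions]\label{lem-averaging}
Let $\mu$ be a probability measure on $X$ and let $x\in X$.
\begin{enumerate}
\item The measure $\mu P$ is quasi-invariant.
\item If $(g_n)_n$ is a Reiter sequence for $\mu P$, then $(p*g_n)_n$ is a Reiter sequence for $\mu$.
\item If $(g_n)_n$ is a Reiter sequence for $\delta_xP$, then $D_{p*g_n}(\gamma)\to0$ for every $\gamma\in G^x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For Borel $f\geq0$, left invariance gives
\[
\int f\,d((\mu P)\circ\lambda)=\iiint p(\zeta)f(\zeta^{-1}\xi)\,d\lambda^y(\xi)\,d\lambda^y(\zeta)\,d\mu(y).
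\]
As $p>0$, a Borel set $B\subset G$ is null for $(\mu P)\circ\lambda$ if and only if
\begin{equation}\label{eq-null}
(\lambda^y\otimes\lambda^y)\{(\zeta,\xi)\mid\zeta^{-1}\xi\in B\}=0\quad\text{for $\mu$-almost every }y.
\end{equation}
Exchanging $\zeta$ and $\xi$ replaces $B$ by $B^{-1}$. This proves (i).

Let $g$ be a density and $\gamma\in G^y$.
For $\xi\in G^y$, consider the function $g_\xi\colon\eta\mapsto g(\xi^{-1}\eta)$ on $G^y$.
By left invariance, $\|g_\zeta-g_\xi\|_{L^1(\lambda^y)}=D_g(\zeta^{-1}\xi)$, and for $\lambda^y$-almost every $\eta$ we have
\[
(p*g)(\eta)=\int p(\zeta)g_\zeta(\eta)\,d\lambda^y(\zeta),\qquad
(p*g)(\gamma^{-1}\eta)=\int p(\gamma^{-1}\xi)g_\xi(\eta)\,d\lambda^y(\xi).
\]
Both $p$ and $p(\gamma^{-1}\,\cdot\,)$ have integral one with respect to $\lambda^y$. Hence
\begin{equation}\label{eq-key}
D_{p*g}(\gamma)\le\iint p(\zeta)p(\gamma^{-1}\xi)D_g(\zeta^{-1}\xi)\,d\lambda^y(\zeta)\,d\lambda^y(\xi)=\int D_g\,d\kappa_\gamma,
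\end{equation}
where the probability measure $\kappa_\gamma$ is the image of $p(\zeta)p(\gamma^{-1}\xi)\,d\lambda^y(\zeta)\,d\lambda^y(\xi)$ under $(\zeta,\xi)\mapsto\zeta^{-1}\xi$.
By \eqref{eq-null}, we have
\[
\int\kappa_\gamma\,d\hat\mu(\gamma)\ll(\mu P)\circ\lambda,
\qquad
\kappa_\gamma\ll(\delta_xP)\circ\lambda\quad\text{for }\gamma\in G^x.
\]
Now (ii) and (iii) follow from \eqref{eq-key} and \eqref{eq-ac}.
\end{proof}

Since all probability measures are now available, we can use the Hahn--Banach argument of \cite{ADR00,FKSV21}.
The groupoid structure need not be continuous for the topology in the next lemma.

\begin{lemma}[Reiter functions on compact sets]\label{lem-compact}
Assume that $G$ is measurewise amenable.
Then there is a Polish topology on $X$, inducing its Borel structure, with the following property.
For every compact $K\subset X$ and every $\varepsilon>0$, there are a density $g$ and an open set $O\supset K$ such that $d_g<\varepsilon$ on $O$.
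\end{lemma}

\begin{proof}
We first find countably many densities that suffice for all measures.
Let $\mathcal A$ be a countable algebra of sets generating the Borel sets of $G$.
Let $\Phi$ be the countable set of $\mathcal A$-simple functions on $G$ with strictly positive rational values.
For $\varphi\in\Phi$, define the density $g_\varphi\coloneqq\varphi p/(\lambda(\varphi p)\circ r)$.
We claim that
\begin{equation}\label{eq-countable}
\inf_{\varphi\in\Phi}\int d_{g_\varphi}\,d\mu=0\quad\text{for every probability measure $\mu$ on $X$}.
\end{equation}

Fix $\mu$ and $\delta>0$.
By measurewise amenability and Lemma~\ref{lem-averaging}(i) and (ii), there is a density $g$ with $\int d_g\,d\mu<\delta$.
Put $\rho\coloneqq\frac12(\mu+\mu P)$.
The set $\Phi$ is dense in the positive cone of $L^1(G,\hat\rho)$, which contains $g/p$.
So there is $\varphi\in\Phi$ with $\int\lambda(|g-\varphi p|)\,d\rho<\delta$.
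Since
\[
\lambda(|\varphi p-g_\varphi|)=|\lambda(\varphi p)-1|\le\lambda(|g-\varphi p|),
\]
the function $e\coloneqq\lambda(|g-g_\varphi|)$ satisfies $\int e\,d\rho<2\delta$.
From $D_{g_\varphi}\le D_g+e\circ r+e\circ s$ we obtain
\[
\int d_{g_\varphi}\,d\mu\le\int d_g\,d\mu+2\int e\,d\rho<5\delta .
\]
This proves \eqref{eq-countable}.

By \cite[Theorem~13.11]{Kec95}, there is a Polish topology on $X$, with the given Borel sets, for which the countably many functions $d_{g_\varphi}$ are continuous.
Let $K$ be compact and $\varepsilon>0$. We may assume $K\neq\emptyset$.
Suppose that the convex hull of $\{d_{g_\varphi}|_K\mid\varphi\in\Phi\}$ is disjoint from the open convex set
\[
\mathcal U\coloneqq\{u\in C(K,\R)\mid\max u<\varepsilon\}.
\]
Then there is a non-zero signed measure $\mu$ on $K$ with $\int u\,d\mu\le\int d_{g_\varphi}\,d\mu$ for all $u\in\mathcal U$ and $\varphi\in\Phi$.
Being bounded above on $\mathcal U$, the measure $\mu$ is positive, and we normalize it to have mass one.
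It follows that $\int d_{g_\varphi}\,d\mu\geq\varepsilon$ for all $\varphi$, contradicting \eqref{eq-countable}.

Hence some convex combination $\sum_it_id_{g_{\varphi_i}}$ is smaller than $\varepsilon$ on $K$, and by continuity on an open set $O\supset K$.
By convexity of the mean defect, $g\coloneqq\sum_it_ig_{\varphi_i}$ is as required.
\end{proof}

We now come to the main new step, in which rates of convergence are averaged.
The series in the proof is the standard construction of an almost superharmonic majorant, familiar from Rubio de Francia's work on weights \cite{RdF84}.
It is essential that the functions $N_n$ do not depend on a measure.

\begin{lemma}[Averaging rates of convergence]\label{lem-rates}
Let $M_n\colon X\to\N$ be Borel functions such that $M_n\to\infty$ in $\sigma$-measure for every quasi-invariant probability measure $\sigma$.
Then there are Borel functions $N_n\colon X\to\N$ with $N_n\le M_n$ such that, for every quasi-invariant probability measure $\sigma$,
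\begin{enumerate}
\item $N_n\to\infty$ in $\sigma$-measure;
\item $(N_n\circ s)/(N_n\circ r)\to1$ in $\hat\sigma$-measure.
\end{enumerate}
\end{lemma}

\begin{proof}
Define
\[
b_n\coloneqq\sum_{j=0}^\infty2^{-j}P^j(2^{-M_n}),\qquad
f_n\coloneqq-\log_2b_n,\qquad
N_n\coloneqq\max\{1,\lceil f_n\rceil\}.
\]
Since $2^{-M_n}\le\frac12$ and $P1=1$, we have $2^{-M_n}\le b_n\le1$.
Thus $0\le f_n\le M_n$, which gives $N_n\le M_n$ and $|N_n-f_n|\le1$.
Moreover,
\begin{equation}\label{eq-super}
Pb_n=2(b_n-2^{-M_n})\le2b_n .
\end{equation}

Let $\sigma$ be quasi-invariant.
Every $\sigma P^j$ is quasi-invariant by Lemma~\ref{lem-averaging}(i), so dominated convergence gives
\[
\int b_n\,d\sigma=\sum_{j=0}^\infty2^{-j}\int2^{-M_n}\,d(\sigma P^j)\longrightarrow0.
\]
This proves (i).

For $C>0$, consider the set
\[
B_{n,C}\coloneqq\{f_n\circ r-f_n\circ s>C\}=\{b_n\circ s>2^C\,b_n\circ r\}\subset G.
\]
By \eqref{eq-super} and Markov's inequality, $B_{n,C}$ has measure at most $2^{1-C}$ for each of the probability measures $p\lambda^x$.
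Hence $\hat\sigma(B_{n,C})\le2^{1-C}$ for all $n$.
By quasi-invariance, the image of $\hat\sigma$ under inversion is a probability measure which is absolutely continuous with respect to $\hat\sigma$.
Therefore $\sup_n\hat\sigma(B_{n,C}^{-1})\to0$ as $C\to\infty$.
Outside $B_{n,C}\cup B_{n,C}^{-1}$ we have $|f_n\circ s-f_n\circ r|\le C$, so
\[
\lim_{C\to\infty}\ \sup_n\ \hat\sigma\{|N_n\circ s-N_n\circ r|>C+2\}=0.
\]
Since $N_n\circ r\to\infty$ in $\hat\sigma$-measure by (i), assertion (ii) follows.
\end{proof}

\begin{defi}[Attainable functions]
A Borel function $u\colon X\to[0,2]$ is \emph{attainable} if there is a sequence of densities $(g_n)_n$ such that $\max\{d_{g_n}-u,0\}\to0$ in $\sigma$-measure for every quasi-invariant probability measure $\sigma$.
\end{defi}

\begin{lemma}[Diagonalization]\label{lem-diagonal}
If $u_m$ is attainable for every $m\in\N$ and $u_m\to u$ pointwise, then $u$ is attainable.
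\end{lemma}

\begin{proof}
For each $m$, let $(g_{m,n})_n$ witness that $u_m$ is attainable.
Let $M_n(x)$ be the largest $M\in\{1,\dots,n\}$ such that
\begin{equation}\label{eq-threshold}
d_{g_{m,n}}(x)\le u_m(x)+\frac2M\quad\text{for all }m\le M.
\end{equation}
Condition \eqref{eq-threshold} always holds for $M=1$, so this defines a Borel function $M_n\colon X\to\N$.
For $n\geq M$, we have
\[
\{M_n<M\}\subset\bigcup_{m\le M}\{d_{g_{m,n}}-u_m>2/M\}.
\]
Hence $M_n\to\infty$ in measure for every quasi-invariant probability measure.
Let $N_n\le M_n$ be given by Lemma~\ref{lem-rates}, and define densities
\[
h_n(\eta)\coloneqq\frac1{N_n(r(\eta))}\sum_{m=1}^{N_n(r(\eta))}g_{m,n}(\eta).
\]

Let $\gamma\in G^x$, and write $N=N_n(x)$ and $N'=N_n(s(\gamma))$.
For $\eta\in G^x$, we have
\begin{align*}
h_n(\eta)-h_n(\gamma^{-1}\eta)
={}&\frac1N\sum_{m=1}^N\bigl(g_{m,n}(\eta)-g_{m,n}(\gamma^{-1}\eta)\bigr)\\
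&+\frac1N\sum_{m=1}^Ng_{m,n}(\gamma^{-1}\eta)-\frac1{N'}\sum_{m=1}^{N'}g_{m,n}(\gamma^{-1}\eta).
\end{align*}
Each function $g_{m,n}(\gamma^{-1}\,\cdot\,)$ has norm one in $L^1(\lambda^x)$.
The norm of the second line is therefore at most the $\ell^1$-distance between the uniform distributions on $\{1,\dots,N\}$ and $\{1,\dots,N'\}$.
This distance equals $2(1-\min\{N,N'\}/\max\{N,N'\})$ and is bounded by
\[
e_n(\gamma)\coloneqq2\min\left\{1,\left|\frac{N_n(s(\gamma))}{N_n(r(\gamma))}-1\right|\right\}.
\]
Consequently,
\[
D_{h_n}(\gamma)\le\frac1{N_n(x)}\sum_{m=1}^{N_n(x)}D_{g_{m,n}}(\gamma)+e_n(\gamma).
\]
We integrate against $p\lambda^x$ and use \eqref{eq-threshold} together with $N_n\le M_n$. This gives
\begin{equation}\label{eq-glued}
d_{h_n}(x)-u(x)\le\frac1{N_n(x)}\sum_{m=1}^{N_n(x)}\bigl(u_m(x)-u(x)\bigr)+\frac2{M_n(x)}+\lambda(e_np)(x).
\end{equation}

Let $\sigma$ be quasi-invariant. We check that each of the three terms on the right tends to zero in $\sigma$-measure.
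The functions
\[
v_L\coloneqq\sup_{N\geq L}\Bigl|\frac1N\sum_{m=1}^N(u_m-u)\Bigr|
\]
decrease pointwise to zero as $L\to\infty$.
The first term is bounded in absolute value by $v_L$ on $\{N_n\geq L\}$, so it tends to zero in measure by Lemma~\ref{lem-rates}(i).
The second term does so because $M_n\to\infty$ in measure.
For the third, $\int\lambda(e_np)\,d\sigma=\int e_n\,d\hat\sigma\to0$ by Lemma~\ref{lem-rates}(ii).
Thus \eqref{eq-glued} shows that $(h_n)_n$ witnesses the attainability of $u$.
\end{proof}

It remains to combine Lemmas~\ref{lem-compact} and~\ref{lem-diagonal}.
We do so by following the proof of the capacitability theorem (see \cite{Cho59} or \cite[Theorem~30.13]{Kec95}).

\begin{theorem}\label{thm-main}
For a standard Borel groupoid $G$ with a Borel Haar system, the following are equivalent.
\begin{enumerate}
\item $G$ is measurewise amenable.
\item There is one sequence of densities $(g_n)_n$ which is a Reiter sequence for every quasi-invariant probability measure.
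\item $G$ is Borel amenable.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (iii)$\Rightarrow$(i) follows from dominated convergence.

(ii)$\Rightarrow$(iii).
For every $x\in X$, the measure $\delta_xP$ is quasi-invariant, so $(g_n)_n$ is a Reiter sequence for it.
By Lemma~\ref{lem-averaging}(iii), $D_{p*g_n}(\gamma)\to0$ for every $\gamma\in G$.

(i)$\Rightarrow$(ii).
We must show that the zero function is attainable.
By Lemma~\ref{lem-diagonal}, it suffices to show that every constant $\varepsilon\in(0,2)$ is attainable.
Fix such an $\varepsilon$.
Call a Borel set $A\subset X$ \emph{small} if the function
\[
u_A\coloneqq\varepsilon\mathbf 1_A+2\cdot\mathbf 1_{X\setminus A}
\]
is attainable.
By Lemma~\ref{lem-diagonal}, the union of an increasing sequence of small sets is small.

Suppose that $X$ is not small.
Equip $X$ with the topology from Lemma~\ref{lem-compact}, a compatible complete metric, and a dense sequence $(x_j)_j$.
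Let $C_{m,k}$ be the union of the closed balls of radius $1/m$ around $x_1,\dots,x_k$.
For fixed $m$, these closed sets increase to $X$ as $k\to\infty$.
Starting from $F_0\coloneqq X$, we can therefore choose $k_1,k_2,\dots$ recursively so that none of the closed sets
\[
F_m\coloneqq F_{m-1}\cap C_{m,k_m}
\]
is small.
Their intersection $K$ is closed and totally bounded, hence compact.
Lemma~\ref{lem-compact} gives a density $g$ and an open set $O\supset K$ with $d_g<\varepsilon$ on $O$.

We claim that $F_m\subset O$ for some $m$.
Otherwise, pick $y_m\in F_m\setminus O$ for every $m$.
For each $l$, all but finitely many $y_m$ lie in $C_{l,k_l}$, so the sequence $(y_m)_m$ is totally bounded.
By completeness it has a convergent subsequence.
The limit lies in every $F_l$ and outside $O$, contradicting $K\subset O$.

For $m$ as in the claim, we have $d_g\le u_{F_m}$ on all of $X$.
The constant sequence $(g)_n$ then shows that $F_m$ is small, which is a contradiction.
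Hence $X$ is small, that is, the constant $\varepsilon$ is attainable.
\end{proof}

We finish with the two applications mentioned in the introduction.

\begin{cor}\label{cor-cber}
For a countable Borel equivalence relation $E$, the following are equivalent.
\begin{enumerate}
\item $E$ is amenable.
\item $E$ is Fr\'echet-amenable.
\item $E$ is measure-hyperfinite.
\end{enumerate}
Moreover, if $E$ is the union of an increasing sequence of amenable Borel subrelations $E_m$, then $E$ is amenable.
\end{cor}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is trivial.

(ii)$\Rightarrow$(i).
For a bounded family $(a_i)_{i\in I_\alpha}$ of real numbers and $\alpha>1$, the upper limit along $\Fr_\alpha$ is the upper limit, as $m\to\infty$, of the upper limits along $\Fr_{\alpha_m}$.
By induction on $\alpha$, upper limits along $\Fr_\alpha$ of uniformly bounded Borel functions are thus Borel and satisfy the reverse Fatou inequality.
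If $(g_i)_{i\in I_\alpha}$ witnesses $\alpha$-amenability, then every probability measure $\sigma$ on $X$ satisfies
\[
\limsup_{\Fr_\alpha}\int D_{g_i}\,d\hat\sigma\le\int\limsup_{\Fr_\alpha}D_{g_i}\,d\hat\sigma=0.
\]
So $E$ is measurewise amenable, and Theorem~\ref{thm-main} applies.

(iii)$\Rightarrow$(i).
Let $\sigma$ be quasi-invariant.
The saturation of a $\sigma$-null Borel set is Borel and null, so there is an invariant conull Borel set $Y$ on which $E$ is an increasing union of finite Borel equivalence relations $R_n$.
Let $g_n(x,\cdot)$ be the uniform distribution on the $R_n$-class of $x$ for $x\in Y$, and let it be $p(x,\cdot)$ for $x\notin Y$.
This is a Reiter sequence for $\sigma$.
Theorem~\ref{thm-main} applies again.

(i)$\Rightarrow$(iii).
This is the Connes--Feldman--Weiss theorem \cite{CFW81}, in the form that an amenable countable Borel equivalence relation is hyperfinite on a conull Borel set for every probability measure (see \cite[Theorem~10.1]{KM04}).

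For the last assertion, let $(g_{m,n})_n$ witness the amenability of $E_m$, and extend these densities by zero to $E$.
Every $(x,y)\in E$ satisfies $\lim_nD_{g_{m,n}}(x,y)=0$ for all large $m$.
Thus $E$ is $2$-amenable, and hence amenable.
\end{proof}

Let $H$ be a second countable locally compact group with a Borel action on a standard Borel space $X$.
The transformation groupoid $X\rtimes H=X\times H$ has $r(x,h)=x$ and $s(x,h)=h^{-1}x$, and a left Haar measure on $H$ gives it a Borel Haar system.
Its measurewise amenability is the Reiter form of Zimmer's amenability for all quasi-invariant measures (see \cite{ADR00}).

\begin{cor}\label{cor-action}
If $X\rtimes H$ is measurewise amenable, then there are Borel functions $a_n\colon X\times H\to[0,\infty)$ with $\int_Ha_n(x,k)\,dk=1$ for all $x$ such that
\[
\sup_{h\in C}\int_H|a_n(x,k)-a_n(h^{-1}x,h^{-1}k)|\,dk\longrightarrow0
\]
for every $x\in X$ and every compact $C\subset H$.
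\end{cor}

\begin{proof}
Take $p(x,h)=q(h)$ for a strictly positive probability density $q$ on $H$.
Let $(g_n)_n$ be as in Theorem~\ref{thm-main}(ii), and put $a_n\coloneqq p*g_n$.
Fix $x\in X$.
By \eqref{eq-key},
\[
D_{a_n}(x,h)\le\int_Hq(h^{-1}k)w_n(k)\,dk,\qquad
w_n(k)\coloneqq\int_Hq(l)D_{g_n}\bigl((x,l)^{-1}(x,k)\bigr)\,dl .
\]
The functions $w_n$ are bounded by $2$.
They tend to zero weak-$*$ in $L^\infty(H)$, by \eqref{eq-null} and \eqref{eq-ac} for the measure $\delta_xP$.
Such convergence is uniform on the norm-compact set $\{q(h^{-1}\,\cdot\,)\mid h\in C\}\subset L^1(H)$.
\end{proof}

\end{document}
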